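\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Ad}{\mathrm{Ad}^2}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The 4-norm of a Maa{\ss} form and central derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L^p$-norm, triple product $L$-functions, central derivatives, adjoint lift}
\subjclass[2020]{11F12, 11F67, 11F70}

\begin{abstract}
We prove an exact formula for the 4-norm of an individual Maa{\ss} newform of prime level $q$ in terms of the central derivatives $L'(1/2,g)$ of the newforms $g$ with root number $-1$. If these derivatives are non-negative, the formula gives the optimal bound for the 4-norm, without a factor $q^{\varepsilon}$. Unconditionally, we lower the exponent of $q$ in the bound for the fourth moment from $1/2$ to $0.218$, and we show that a large 4-norm forces a real zero off the critical line.
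\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime. The surface $X_0(q)=\Gamma_0(q)\backslash\mathbb{H}$ has volume $V=\frac{\pi}{3}(q+1)$. We take all norms with respect to its probability measure and write
\[
\langle u,v\rangle=\frac1V\int_{X_0(q)}u(z)v(z)\frac{dx\,dy}{y^2}.
\]
Let $f$ be a real-valued Hecke--Maa{\ss} newform of level $q$ with $\|f\|_2=1$ and spectral parameter $t_f$. When $t_f$ is bounded and $q$ grows, the values of $f$ should become Gaussian. In particular one conjectures
\begin{equation}\label{conj}
\|f\|_4\ll q^{\varepsilon}.
\end{equation}
With respect to the hyperbolic measure this is the bound $q^{-1/4+\varepsilon}$.

Blomer \cite{Bl} proved \eqref{conj} on average over $f$, and Khayutin, Nelson and Steiner \cite{KNS} obtained a pointwise version of that average. For an individual Maa{\ss} form, the best published bound known to me is $\|f\|_4^4\ll q^{1/2+\varepsilon}$, due to Liu, Masri and Young \cite{LMY}. Buttcane and Khan \cite{BuK} reached $q^{1/4-\delta}$ for holomorphic forms of large fixed weight. The analogue of \eqref{conj} is now known in the eigenvalue aspect \cite{Ki} and in the depth aspect \cite{Fi}. In the weight aspect, Zenz \cite{Ze} deduced a bounded 4-norm from the Riemann hypothesis for triple product $L$-functions.

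Let $\B_q$ be the set of even Hecke--Maa{\ss} newforms of level $q$, and let $\B_q^{\pm}$ consist of those with root number $\pm1$. We write $\Lambda=L_\infty L$ for an $L$-function with its gamma factors (but no power of the conductor), and $\xi$ for the completed zeta function. Put
\begin{equation}\label{weight}
w_f(g)=\frac{V}{4q^2}\,\frac{L_\infty(1/2,g)\,\Lambda(1/2,\Ad f\times g)}{\Lambda(1,\Ad f)^2\,\Lambda(1,\Ad g)}.
\end{equation}
These weights are non-negative by a theorem of Lapid \cite{La}. Watson's formula gives
\begin{equation}\label{rough}
\|f\|_4^4=1+\sum_{g\in\B_q^+}w_f(g)L(1/2,g)+(\text{oldforms and Eisenstein series}).
\end{equation}
This is a mean of about $q$ central values of conductor $q^5$. The known route from here to \eqref{conj} is the Lindel\"of hypothesis. Our main result shows that the same quantity is determined by the forms in $\B_q^-$, which do not occur in \eqref{rough} at all.

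\begin{theorem}\label{thm1}
For every prime $q$ and every $f$ as above we have
\begin{equation}\label{main}
\begin{split}
\|f\|_4^4&+\frac{6}{\log q}\sum_{g\in\B_q^-}w_f(g)L'(1/2,g)+3\mathcal{R}(f)\\
&=\frac{q+1}{q-1}\left(9-\frac{6}{q-1}+\frac{12}{\log q}\Bigl(\frac{\Lambda'}{\Lambda}(1,\Ad f)-\frac{\xi'}{\xi}(2)\Bigr)\right),
\end{split}
\end{equation}
where $\mathcal{R}(f)\geq0$ is the contribution from level one defined in \eqref{defR}.
\end{theorem}

The identity is unconditional and involves no average over $f$. Its right hand side is bounded when $t_f$ is. Hence a condition on the \emph{signs} of the derivatives replaces the Lindel\"of hypothesis, and it gives more than \eqref{conj}.

\begin{cor}\label{cor1}
Suppose that
\begin{equation}\label{sign}
L'(1/2,g)\geq0\quad\text{for all }g\in\B_q^-.
\end{equation}
Then every Hecke--Maa{\ss} newform $f$ of level $q$ satisfies
\[
\|f\|_4^4\ll1+\frac{\log(2+|t_f|)}{\log q}
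\]
with an absolute implied constant. If moreover $t_f$ is bounded and $L(s,\Ad f)$ satisfies the Riemann hypothesis, then $\|f\|_4^4\leq9+o(1)$ as $q\to\infty$.
\end{cor}

Condition \eqref{sign} holds if the degree two functions $L(s,g)$ have no zeros on the real segment $(1/2,1)$. Its analogue for holomorphic forms of weight two follows from the Gross--Zagier formula \cite{GZ}. I cannot prove it for Maa{\ss} forms, so \emph{this paper does not establish \eqref{conj} unconditionally}. Notice, however, that Corollary \ref{cor1} needs neither the Ramanujan conjecture nor any upper bound for central values. One expects that the three terms on the left of \eqref{main} tend to $3$, $6$ and $0$.

Theorem \ref{thm1} comes from a period formula for the 4-norm. Let $\varphi$ be the cusp form on $GL_3$ in the adjoint lift of $f$ that is Iwahori-fixed at $q$ and spherical elsewhere, normalized as in Section \ref{lift}.

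\begin{theorem}\label{thm2}
We have
\[
\|f\|_4^4=\frac{1}{2q\Lambda(1,\Ad f)^2}\int_0^\infty\!\!\int_0^\infty\varphi\bigl(\diag(ab,b,1)\bigr)\frac{da\,db}{ab}.
\]
\end{theorem}

Since the lift is Steinberg at $q$, the integrand is invariant under cyclic permutations of $a$, $b$ and $1/(qab)$. Its logarithmic centre of mass therefore lies at $a=q^{-1/3}$. On the other hand, the functional equation of $L(s,g)$ reflects at $a=q^{-1/2}$. The difference $\frac12-\frac13=\frac16$ produces \eqref{main}.

The same period also bounds the total mass of the weights.

\begin{theorem}\label{thm3}
For $|t_f|\leq T$ and any $A\geq0$, $\varepsilon>0$ we have
\[
\sum_{g\in\B_q}w_f(g)(1+|t_g|)^A+\mathcal{R}(f)\ll_{T,A,\varepsilon}q^{\varepsilon}.
\]
\end{theorem}

This is the Lindel\"of bound on average for $L(1/2,\Ad f\times g)$. It is the analogue for Maa{\ss} forms of \cite[Theorem 1.2]{BuK}, which was anticipated there. It has the following unconditional consequences.

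\begin{cor}\label{cor2}
Let $|t_f|\leq T$ and $\delta>\varepsilon>0$.

a) We have $\|f\|_4^4\ll_{T,\varepsilon}q^{167/768+\varepsilon}$.

b) If $\|f\|_4^4\geq q^{\delta}$ and $q$ is large in terms of $T,\delta,\varepsilon$, then there is $g\in\B_q^-$ with $|t_g|\leq q^{\varepsilon}$ and $L'(1/2,g)\leq-q^{\delta-\varepsilon}$. In particular, $L(s,g)$ has a real zero in $(1/2,1)$.
\end{cor}

The closest earlier work is the spectral reciprocity formula of Blomer and Khan \cite{BlK} for moments of $L(s,\Pi\times g)L(w,g)$, where $\Pi$ is a form of level one on $GL_3$. Nunes \cite{Nu} derived such a formula by letting a Weyl element act on a torus period, and Sections \ref{trafo} and \ref{eis} follow his spectral expansion of this period. Humphries and Khan \cite{HK} applied reciprocity to the 4-norm in the eigenvalue aspect, and Kwan \cite{Kw} treated the first moment of $L(1/2,\Pi\times g)$ by periods. The new features here are the Iwahori vector at a prime where $\Pi$ itself ramifies, and the identity obtained by differentiating its symmetry. The shape of \eqref{main} was suggested by Arakelov theory, where heights are accompanied by local terms at the bad primes, cf.\ \cite{Zh}. The proof uses no geometry.

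Sections \ref{fourier} and \ref{triple} fix normalizations and recall known formulas. Section \ref{lift} constructs $\varphi$ and computes its restriction to $GL_2$. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{trafo} and \ref{eis}, Theorem \ref{thm3} in Section \ref{estimate}, and the corollaries in Section \ref{cors}.

\section{Fourier expansions}\label{fourier}

Let $\B_1$ be the set of even Hecke--Maa{\ss} cusp forms of level one. Unlike $f$, the forms $g\in\B_1\cup\B_q$ are normalized arithmetically:
\begin{equation}\label{four}
g(z)=2\sqrt y\sum_{n\neq0}\lambda_g(|n|)K_{it_g}(2\pi|n|y)e(nx).
\end{equation}
With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $L_\infty(s,g)=\Gamma_\R(s+it_g)\Gamma_\R(s-it_g)$ we have
\begin{equation}\label{hecke}
\int_0^\infty g(iy)y^{\beta}\frac{dy}{y}=\Lambda(1/2+\beta,g).
\end{equation}
For $g\in\B_q$ put $\epsilon_g=-q^{1/2}\lambda_g(q)=\pm1$. Then
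\begin{equation}\label{fe}
g(-1/(qz))=\epsilon_g\,g(z),\qquad\Lambda(s,g)=\epsilon_g\,q^{1/2-s}\Lambda(1-s,g).
\end{equation}
In level one, $\Lambda(s,g)=\Lambda(1-s,g)$. We use the Kim--Sarnak bounds towards the Ramanujan conjecture without further comment.

Let $E(z,s)$ be the Eisenstein series of level one and put $E_t(z)=\xi(1+2it)E(z,1/2+it)$. For real $t$ this function is real. Its non-constant part has the shape \eqref{four} and satisfies \eqref{hecke} for $\Re\beta>1/2$, with $\Lambda(s,E_t)=\xi(s+it)\xi(s-it)$. We combine the cusp forms and Eisenstein series of level one in the notation
\[
\int_{(1)}F(g)\,dg=\sum_{g\in\B_1}\frac{F(g)}{\|g\|_2^2}+\frac1{12}\int_\R\frac{F(E_t)}{|\xi(1+2it)|^2}\,dt.
\]
The Eisenstein series $\mathcal{E}_\infty$ and $\mathcal{E}_0$ at the two cusps of $X_0(q)$ are interchanged by $z\mapsto-1/(qz)$, and
\begin{equation}\label{cusps}
E(z,s)=\mathcal{E}_\infty(z,s)+q^s\mathcal{E}_0(z,s),\qquad E(qz,s)=q^s\mathcal{E}_\infty(z,s)+\mathcal{E}_0(z,s).
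\end{equation}

For $g$ of level one, cuspidal or not, define
\[
\rho_g=\frac{q^{1/2}\lambda_g(q)}{q+1}\in(-1,1),\qquad g^{\perp}(z)=g(qz)-\rho_g\,g(z).
\]
If $g$ is cuspidal, then $g^\perp$ is orthogonal to $g$ and $\|g^\perp\|_2^2=(1-\rho_g^2)\|g\|_2^2$, see \cite[Proposition 2.6]{ILS}. By \eqref{cusps}, the coordinate vectors of $E_t$ and $E_t^\perp$ with respect to $\mathcal{E}_\infty,\mathcal{E}_0$ satisfy the same relations. So the spectral expansion \cite[Theorem 7.3]{Iw} of a smooth even function $u$ on $X_0(q)$, rapidly decaying along with its derivatives, reads
\begin{equation}\label{spec}
u=\langle u,1\rangle+\sum_{g\in\B_q}\frac{\langle u,g\rangle}{\|g\|_2^2}\,g+\int_{(1)}\Bigl(\langle u,g\rangle g+\frac{\langle u,g^\perp\rangle}{1-\rho_g^2}\,g^\perp\Bigr)dg.
\end{equation}

Finally, for an arithmetically normalized newform $g$ of level $q$ and either parity, unfolding gives
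\begin{equation}\label{RS}
V\langle|g|^2,\mathcal{E}_\infty(\cdot,s)\rangle=\frac{\xi(s)\Lambda(s,\Ad g)}{(1+q^{-s})\,\xi(2s)}.
\end{equation}
We take the residue at $s=1$, and argue in the same way in level one. This yields
\begin{equation}\label{norm}
\|g\|_2^2=\frac{\Lambda(1,\Ad g)}{\xi(2)}\times\begin{cases}q/(q+1),&\text{level }q,\\1,&\text{level }1.\end{cases}
\end{equation}
Note that $\xi(2)=\pi/6$, so that $V=2\xi(2)(q+1)$.

\section{Triple product $L$-functions}\label{triple}

From now on we write $\Pi=\Ad f$ and
\[
H=2q\,\Lambda(1,\Pi)^2.
\]
By \cite{GJ}, $\Pi$ is a self-dual cuspidal representation of $GL_3$ with trivial central character. It is the Steinberg representation at $q$ and is spherical at all other places, including infinity. By \cite{HL} we have $H\gg_{T,\varepsilon}q^{1-\varepsilon}$ for $|t_f|\leq T$. The Euler factor of $\Pi\times g$ at $q$ is
\begin{equation}\label{euler}
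L_q(s,\Pi\times g)=\begin{cases}(1-\lambda_g(q)q^{-s})^{-1}(1-\lambda_g(q)q^{-s-1})^{-1},&g\in\B_q,\\L_q(s+1,g),&g\text{ of level one}.\end{cases}
\end{equation}
By \cite{LR} and \cite[Theorem 1.1]{La} we have
\begin{equation}\label{pos}
\Lambda(1/2,g)\geq0,\qquad\Lambda(1/2,\Pi\times g)\geq0
\end{equation}
for cuspidal $g$. For $g=E_t$ these numbers are $|\xi(1/2+it)|^2$ and $|\Lambda(1/2+it,\Pi)|^2$.

The function $f^2$ is even and invariant under $z\mapsto-1/(qz)$. Hence \eqref{cusps}, \eqref{RS} and \eqref{norm} give
\begin{equation}\label{fE}
\langle f^2,\xi(2s)E(\cdot,s)\rangle=\frac{q^s\xi(s)\Lambda(s,\Pi)}{2q\Lambda(1,\Pi)}.
\end{equation}
The left hand side is invariant under $s\mapsto1-s$, so
\begin{equation}\label{fePi}
\Lambda(1-s,\Pi)=q^{2s-1}\Lambda(s,\Pi).
\end{equation}

For cuspidal $g$, the formula of Watson and Ichino \cite{Wa, Ic} states in our normalization that
\[
\frac{\langle f^2,g\rangle^2}{\|g\|_2^2}=\frac{\Lambda(1/2,g)\Lambda(1/2,\Pi\times g)}{\Lambda(1,\Pi)^2\Lambda(1,\Ad g)}\times\begin{cases}V/(4q^2),&g\in\B_q,\\\pi/(24q),&g\in\B_1.\end{cases}
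\]
The first case is \cite[Theorem 3]{Wa}. The second has the same archimedean factor, and its local factor $1/q$ at $q$ is computed in \cite[Section 4]{Ne}. Together with \eqref{norm} and \eqref{fE} we obtain
\[
\langle f^2,g\rangle^2=\frac{\Lambda(1/2,g)\Lambda(1/2,\Pi\times g)}{H}\times\begin{cases}1,&g\in\B_q,\\1/2,&g\in\B_1\text{ or }g=E_t.\end{cases}
\]
By \eqref{norm}, the weights \eqref{weight} can be written as
\begin{equation}\label{weight2}
w_f(g)=\frac{L_\infty(1/2,g)\Lambda(1/2,\Pi\times g)}{H\|g\|_2^2}.
\end{equation}
Since $\langle f^2,g^\perp\rangle=(1-\rho_g)\langle f^2,g\rangle$, the expansion \eqref{spec} gives the precise form of \eqref{rough}:
\begin{equation}\label{parseval}
\|f\|_4^4=1+\sum_{g\in\B_q^+}w_f(g)L(1/2,g)+\frac1H\int_{(1)}\frac{\Lambda(1/2,g)\Lambda(1/2,\Pi\times g)}{1+\rho_g}\,dg.
\end{equation}
The remaining quantity in Theorem \ref{thm1} is
\begin{equation}\label{defR}
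\mathcal{R}(f)=\frac1H\int_{(1)}\frac{\Lambda(1/2,g)\Lambda(1/2,\Pi\times g)}{1-\rho_g}\,dg,
\end{equation}
and it is non-negative by \eqref{pos}.

\section{The adjoint lift}\label{lift}

Let $N$ be the upper triangular unipotent subgroup of $GL_3$ and $\psi$ its standard character. Let $I\subseteq GL_3(\Z_q)$ be the group of matrices that are upper triangular modulo $q$. Put
\[
\tau=\begin{pmatrix}0&1&0\\0&0&1\\q&0&0\end{pmatrix},\qquad
\sigma=\begin{pmatrix}0&1&0\\1&0&0\\0&0&1\end{pmatrix},\qquad
\sigma_0=\begin{pmatrix}0&0&q^{-1}\\0&1&0\\q&0&0\end{pmatrix}.
\]
For a monomial matrix $w$ define $\ell(w)$ by $\#(IwI/I)=q^{\ell(w)}$. The $I$-fixed vectors in the Steinberg representation form a line, on which the Hecke operator $\sum_{x\in IwI/I}\Pi_q(x)$ acts by $(-1)^{\ell(w)}$, see \cite{Bo, BaK}. In particular, $\tau$ normalizes $I$ and acts trivially on this line.

Let $W_q\neq0$ be an $I$-fixed Whittaker function of $\Pi_q$. The following lemma is a special case of the formula in \cite{BaK}. We include the short proof.

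\begin{lemma}\label{whit}
We can normalize $W_q(1)=1$. For $d=\diag(q^{n+j},q^j,1)$ we then have
\[
W_q(d)=\delta_{n\geq0}\,\delta_{j\geq0}\,q^{-2(n+j)},\qquad W_q(d\sigma)=-\delta_{n\geq-1}\,\delta_{j\geq0}\,q^{-2(n+j)-1}.
\]
\end{lemma}

\textbf{Proof.} We have $W_q(w)=0$ unless $\psi$ is trivial on $N\cap wIw^{-1}$. This gives the support conditions. Now let $w=d$ or $w=d\sigma$ lie in the stated range, with $n+j\geq0$. Then $IwI=N(\Z_q)wI$, and $\ell(w)$ equals $2(n+j)$ or $2(n+j)+1$ respectively. The Hecke relation, evaluated at the identity, reads $q^{\ell(w)}W_q(w)=(-1)^{\ell(w)}W_q(1)$.

There remains the case $n=-1$, $j=0$, in which $d\sigma\tau=\sigma_0$. The cosets in $(I\cup I\sigma_0I)/I$ are represented by $\sigma_0$ and by the $q$ elementary matrices with upper right entry $x/q$, where $x$ runs modulo $q$. The character $\psi$ is trivial on the latter. Since $\ell(\sigma_0)=1$, we obtain $W_q(\sigma_0)+qW_q(1)=0$.

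Finally, $W_q(1)=0$ would imply that $W_q$ vanishes on the embedded $GL_2(\Q_q)$. This is impossible by the theory of the Kirillov model.\\

For $p\neq q$ let $W_p$ be the spherical Whittaker function with $W_p(1)=1$. At infinity we take the spherical function whose value at $\diag(y_1y_2,y_2,1)$ is
\[
W_\infty(y_1,y_2)=y_1y_2\int_0^\infty K_{2it_f}\bigl(2\pi y_1\sqrt{1+u}\bigr)K_{2it_f}\bigl(2\pi y_2\sqrt{1+1/u}\bigr)\frac{du}{u}.
\]
Since $K_{2it_f}(x)\ll_s x^{-1-s}$ for $s\geq0$, we have
\begin{equation}\label{arch}
W_\infty(y_1,y_2)\ll_{s_1,s_2}y_1^{-s_1}y_2^{-s_2}\qquad(s_1,s_2\geq0).
\end{equation}
Let $\varphi\in\Pi$ be the cusp form with Whittaker function $\kappa\prod_vW_v$. The constant $\kappa$ will be chosen in Lemma \ref{coeff}. We evaluate $\varphi$ on real matrices and put
\[
P(a,b)=\varphi\bigl(\diag(ab,b,1)\bigr),\qquad a,b>0.
\]
As $\varphi$ is cuspidal, $P$ decays faster than any power of $\max(a,a^{-1},b,b^{-1})$.

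\begin{lemma}\label{sym}
If $abc=1/q$, then $P(a,b)=P(b,c)=P(c,a)$. Moreover, $|P(a,b)|=|P(b,a)|$.
\end{lemma}

\textbf{Proof.} The rational matrix $\tau$ lies in $GL_3(\Z_p)$ for $p\neq q$, and it fixes $W_q$. Hence $\varphi(\tau h)=\varphi(h)$ for $h\in GL_3(\R)$. The first claim follows because $\tau\,\diag(ab,b,1)\in\diag(b,1,qab)\,SO(3)$.

Let $J$ be the antidiagonal permutation matrix. By self-duality and multiplicity one, $h\mapsto\varphi(J\,{}^th^{-1}J)$ belongs to $\Pi$. This function is fixed by the same compact group as $\varphi$, so it equals $\pm\varphi$. This gives the second claim.\\

We restrict $\varphi$ to $GL_2$ and integrate over the centre:
\[
\Phi(x+iy)=\int_0^\infty\varphi\begin{pmatrix}by&bx&0\\0&b&0\\0&0&1\end{pmatrix}\frac{db}{b}.
\]
This is a smooth even function on $X_0(q)$ that decays rapidly at both cusps, as do its derivatives.

\begin{lemma}\label{coeff}
There is a real number $\kappa$, depending only on $q$ and with $|\kappa|\asymp1$, such that
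\[
\langle\Phi,g\rangle=\epsilon_g\Lambda(1/2,\Pi\times g)\qquad(g\in\B_q),
\]
while for $g\in\B_1$ and for $g=E_t$ we have
\[
\langle\Phi,g\rangle=0,\qquad\langle\Phi,g(q\,\cdot)\rangle=\langle\Phi,g^\perp\rangle=\Lambda(1/2,\Pi\times g).
\]
Moreover, $\langle\Phi,1\rangle=0$.
\end{lemma}

\textbf{Proof.} Let $u$ be $g$ or $g(q\,\cdot)$, and let $W$ be the component at $q$ of its Whittaker function for the conjugate additive character. Up to an absolute constant, $\langle\Phi,u\rangle$ is the value at $s=1/2$ of the $GL_3\times GL_2$ Rankin--Selberg integral of $\varphi$ and $u$. For large $\Re s$ this integral unfolds into a product of local integrals, also when $u$ is an Eisenstein series; see \cite[Section 4]{Nu}. The factor at $p\neq q$ is $L_p(s,\Pi\times g)$. The factor at infinity is an absolute constant times $L_\infty(s,\Pi\times g)$ by \cite{Bu, St}. Therefore
\[
\langle\Phi,u\rangle=c_0\,\kappa\,\frac{\Psi(W)}{L_q(1/2,\Pi\times g)}\,\Lambda(1/2,\Pi\times g)
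\]
with an absolute constant $c_0>0$. Here $\Psi(W)$ is the integral of $W_q(\diag(h,1))W(h)$ over $GL_2(\Q_q)$ modulo its upper unipotent subgroup.

Write $a_n=\diag(q^n,1)$ and $\omega=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We use the Iwasawa decomposition $h=q^ja_nk$, in which $a_n$ carries the weight $q^n$. The two Iwahori double cosets in $GL_2(\Z_q)$ have measures $1/(q+1)$ and $q/(q+1)$. Inserting Lemma \ref{whit} and summing over $j$, we find
\[
\Psi(W)=\frac{\Sigma(W)}{(q+1)(1-q^{-2})},\qquad\Sigma(W)=\sum_{n\geq0}\frac{W(a_n)}{q^n}-\sum_{n\geq-1}\frac{W(a_n\omega)}{q^n}.
\]
These sums converge absolutely in the cases below.

Let $g\in\B_q$ and $\eta=-\epsilon_g$. Then $W(a_n)=\delta_{n\geq0}\,\eta^nq^{-n}$, and the Atkin--Lehner relation gives $W(a_n\omega)=-\eta W(a_{n+1})$. By \eqref{euler} we obtain
\[
\Sigma(W)=\frac{1+\eta q}{1-\eta q^{-2}}=-\epsilon_g\,q(1-q^{-2})L_q(1/2,\Pi\times g).
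\]

Now let $g$ have level one, with spherical Whittaker function $W^\circ(a_n)=\delta_{n\geq0}\,\lambda_g(q^n)q^{-n/2}$. Clearly $\Sigma(W^\circ)=0$. The form $g(q\,\cdot)$ corresponds to $W(h)=W^\circ(ha_{-1})$. Here $W(a_n)=W^\circ(a_{n-1})$ and $W(a_n\omega)=W^\circ(a_{n+1})$, so that
\[
\Sigma(W)=(q^{-1}-q)L_q(3/2,g)=-q(1-q^{-2})L_q(1/2,\Pi\times g).
\]
The formulas of the lemma follow with $\kappa=-(q+1)/(c_0q)$. Finally, $\langle\Phi,E(\cdot,s)\rangle$ vanishes identically by analytic continuation. Its residue at $s=1$ gives $\langle\Phi,1\rangle=0$.

\section{The main transformation}\label{trafo}

We study the entire function
\[
Z(\beta)=\int_0^\infty\!\!\int_0^\infty P(a,b)\,a^{\beta}\,\frac{da\,db}{ab}=\int_0^\infty\Phi(iy)y^{\beta}\frac{dy}{y}.
\]
The substitution $(a,b)\mapsto(b,c)$ with $c=1/(qab)$ preserves the measure. By Lemma \ref{sym}, the integrals of $P\log a$, $P\log b$ and $P\log c$ are therefore equal. Their sum is $-Z(0)\log q$. Hence
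\begin{equation}\label{centre}
\frac{d}{d\beta}\bigl(q^{\beta/3}Z(\beta)\bigr)\Big|_{\beta=0}=0.
\end{equation}

Next we expand $Z$ spectrally. Define
\[
R(\beta)=\frac{V\Lambda(1+\beta,\Pi)\Lambda(-\beta,\Pi)}{(q^{2+2\beta}-1)\,\xi(2+2\beta)}=\frac{Vq^{1+2\beta}\Lambda(1+\beta,\Pi)^2}{(q^{2+2\beta}-1)\,\xi(2+2\beta)},
\]
where we used \eqref{fePi}, and put
\[
\begin{split}
S(\beta)={}&\sum_{g\in\B_q}\epsilon_g\frac{\Lambda(1/2,\Pi\times g)\Lambda(1/2+\beta,g)}{\|g\|_2^2}\\
&+\int_{(1)}\Lambda(1/2,\Pi\times g)\Lambda(1/2+\beta,g)\frac{q^{-\beta}-\rho_g}{1-\rho_g^2}\,dg.
\end{split}
\]
For fixed $f$, Stirling's formula and standard bounds for $L$-functions show that $\Lambda(1/2,\Pi\times g)/\|g\|_2^2$ decays exponentially in $t_g$. The same holds for its Eisenstein analogue. Thus $S(\beta)$ converges absolutely and is holomorphic away from the lines $\Re\beta=\pm1/2$.

\begin{lemma}\label{expand}
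For $\Re\beta>2$ we have
\begin{equation}\label{right}
Z(\beta)=q^{1+\beta}R(\beta)+S(\beta)
\end{equation}
and
\begin{equation}\label{left}
\begin{split}
q^{-\beta}Z(-\beta)+R(\beta)={}&\sum_{g\in\B_q}\frac{\Lambda(1/2,\Pi\times g)\Lambda(1/2+\beta,g)}{\|g\|_2^2}\\
&+\int_{(1)}\Lambda(1/2,\Pi\times g)\Lambda(1/2+\beta,g)\frac{1-\rho_gq^{-\beta}}{1-\rho_g^2}\,dg.
\end{split}
\end{equation}
\end{lemma}

\textbf{Proof.} By Lemma \ref{coeff} and analytic continuation,
\[
\langle\Phi,E(\cdot,s)\rangle=0,\qquad\langle\Phi,E(q\,\cdot,s)\rangle=\frac{\Lambda(s,\Pi)\Lambda(1-s,\Pi)}{\xi(2s)}.
\]
Solving \eqref{cusps} for $\mathcal{E}_\infty$ and $\mathcal{E}_0$, we obtain
\[
V\langle\Phi,\mathcal{E}_\infty(\cdot,1+\beta)\rangle=q^{1+\beta}R(\beta),\qquad V\langle\Phi,\mathcal{E}_0(\cdot,1+\beta)\rangle=-R(\beta).
\]
By unfolding, these are the Mellin transforms of the constant terms at infinity of $\Phi(z)$ and of $\Phi(-1/(qz))$.

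Now expand $\Phi$ by \eqref{spec} and Lemma \ref{coeff}, remove the constant term on both sides, and apply \eqref{hecke} termwise. The exponential decay of the coefficients and the bound $|K_{it_g}(x)|\leq K_{1/4}(x)$ justify the interchange. This proves \eqref{right}. The same argument for $\Phi(-1/(qz))$ proves \eqref{left}, because the Fricke involution multiplies $g\in\B_q$ by $\epsilon_g$ and sends $g^\perp$ to $g-\rho_g\,g(q\,\cdot)$.

\section{The contribution of the Eisenstein series}\label{eis}

On the way from \eqref{right} to $\beta=0$, the continuous spectrum produces a second explicit term.

\begin{lemma}\label{cont}
For $|\Re\beta|<1/2$ we have
\[
Z(\beta)=q^{1+\beta}R(\beta)-q^{-\beta}R(-\beta)+S(\beta).
\]
\end{lemma}

\textbf{Proof.} Formula \eqref{right} remains valid in $\Re\beta>1/2$. The Eisenstein part of $S(\beta)$ is
\[
\frac{1}{12i}\int_{(0)}h(u,\beta)\,\xi(1/2+\beta+u)\,\xi(1/2+\beta-u)\,du,
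\]
where
\[
h(u,\beta)=\frac{\Lambda(1/2+u,\Pi)\Lambda(1/2-u,\Pi)}{\xi(1+2u)\xi(1-2u)}\cdot\frac{q^{-\beta}-\rho(u)}{1-\rho(u)^2},\qquad\rho(u)=\frac{q^{1/2+u}+q^{1/2-u}}{q+1}.
\]
The function $h$ is even in $u$ and holomorphic near the imaginary axis. Let $\beta$ cross the line $\Re\beta=1/2$ near the point $1/2+i$. Then the two simple poles $u=\pm(1/2-\beta)$ cross the contour. They contribute equally, and $\xi$ has residue $1$ at $1$. So the continuation of $S$ is
\[
S(\beta)+\frac{\pi}{3}\,h(1/2-\beta,\beta)\,\xi(2\beta).
\]
At $u=1/2-\beta$ we have
\[
q^{-\beta}-\rho(u)=\frac{q^{-\beta}-q^{\beta}}{q+1},\qquad1-\rho(u)^2=\frac{(q^{2\beta}-1)(q^{2-2\beta}-1)}{(q+1)^2}.
\]
Hence the extra term equals $-q^{-\beta}R(-\beta)$. All terms in the lemma are holomorphic in $|\Re\beta|<1/2$, so the identity holds throughout this strip.\\

\textbf{Proof of Theorem \ref{thm2}.} We have $R(0)=H/(q-1)$, so Lemma \ref{cont} gives $Z(0)=H+S(0)$. Since $\Lambda(1/2,g)=0$ for $g\in\B_q^-$, a comparison with \eqref{weight2} and \eqref{parseval} shows that $Z(0)=H\|f\|_4^4$.\\

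\textbf{Proof of Theorem \ref{thm1}.} For a function $F$ holomorphic at $0$ write
\[
\mathcal{D}F=\frac{6}{H\log q}\,\frac{d}{d\beta}\bigl(q^{\beta/3}F(\beta)\bigr)\Big|_{\beta=0}.
\]
By \eqref{centre} we have $\mathcal{D}Z=0$. We apply $\mathcal{D}$ to each term in Lemma \ref{cont}.

For $g\in\B_q^+$, the functional equation \eqref{fe} gives $\Lambda'(1/2,g)=-\frac12\Lambda(1/2,g)\log q$. So $g$ contributes
\[
6\Bigl(\frac13-\frac12\Bigr)w_f(g)L(1/2,g)=-w_f(g)L(1/2,g).
\]
For $g\in\B_q^-$ the central value vanishes and $\epsilon_g=-1$, so $g$ contributes
\[
-\frac{6}{\log q}\,w_f(g)L'(1/2,g).
\]
In level one, $\Lambda(1/2+\beta,g)$ is even in $\beta$. Here $H^{-1}\Lambda(1/2,g)\Lambda(1/2,\Pi\times g)$ occurs with the coefficient
\[
\frac{2(1-\rho_g)-6}{1-\rho_g^2}=-\frac{1}{1+\rho_g}-\frac{3}{1-\rho_g}.
\]
By \eqref{parseval} and \eqref{defR}, these three contributions add up to
\begin{equation}\label{DS}
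\mathcal{D}S=1-\|f\|_4^4-\frac{6}{\log q}\sum_{g\in\B_q^-}w_f(g)L'(1/2,g)-3\mathcal{R}(f).
\end{equation}

For the explicit terms put $\mathcal{L}=\frac{\Lambda'}{\Lambda}(1,\Pi)-\frac{\xi'}{\xi}(2)$. The second expression for $R$ shows that
\[
\frac{R'(0)}{R(0)}=2\mathcal{L}-\frac{2\log q}{q^2-1}.
\]
Consequently
\[
\begin{split}
\mathcal{D}\bigl(q^{1+\beta}R(\beta)-q^{-\beta}R(-\beta)\bigr)&=\frac{6}{q-1}\Bigl(\frac{4q+2}{3}+\frac{q+1}{\log q}\,\frac{R'(0)}{R(0)}\Bigr)\\
&=\frac{q+1}{q-1}\Bigl(9-\frac{6}{q-1}+\frac{12\mathcal{L}}{\log q}\Bigr)-1.
\end{split}
\]
The sum of this expression and \eqref{DS} is zero, which is \eqref{main}.

\section{Estimating the period}\label{estimate}

For real $\beta>2$ every term on the right of \eqref{left} is non-negative. To prove Theorem \ref{thm3} it therefore suffices to bound $Z(-\beta)$, and we shall see that this requires no cancellation. In this section $|t_f|\leq T$.

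\begin{lemma}\label{point}
Let $s\geq3$ and $a\leq b$, and put $Y=ab$. Then
\[
P(a,b)\ll_{T,s,\varepsilon}q^{1+\varepsilon}(1+Y)Y^{-s}.
\]
\end{lemma}

\textbf{Proof.} The Fourier expansion writes $P(a,b)$ as the sum of the values of $\kappa\prod_vW_v$ at $\diag(\gamma,1)\diag(ab,b,1)$, where $\gamma$ runs over $GL_2(\Q)$ modulo its upper unipotent subgroup. We write $\gamma=\diag(m_1m_2,m_2)\gamma'$ with $m_1,m_2\in\Q^\times$ and $\gamma'\in SL_2(\Z)$. The bottom row $(r,d)$ of $\gamma'$ runs over coprime pairs up to sign. The archimedean factor has absolute value $|W_\infty(|m_1|y_1,|m_2|y_2)|$, where
\[
y_1=\frac{a}{r^2a^2+d^2},\qquad y_2=b\,(r^2a^2+d^2)^{1/2}.
\]
We fix $s_1,s_2>0$, insert \eqref{arch}, and sum over $m_1$ and $m_2$.

The primes $p\neq q$ contribute
\[
\sum_{q\nmid n_1n_2}\frac{|A_\Pi(n_1,n_2)|}{n_1^{1+s_1}n_2^{1+s_2}}\ll q^{\varepsilon},
\]
where $A_\Pi(n_1,n_2)$ are the Fourier coefficients of $\Pi$. This bound follows from the Hecke relations
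\[
A_\Pi(n_1,n_2)=\sum_{k\mid(n_1,n_2)}\mu(k)A_\Pi\Bigl(\frac{n_1}{k},1\Bigr)A_\Pi\Bigl(\frac{n_2}{k},1\Bigr),\qquad A_\Pi(n,1)=\sum_{klm^2=n}\mu(k)\lambda_f(l)^2
\]
and the estimate $\sum_{n\leq x}\lambda_f(n)^2\ll x(qx)^{\varepsilon}$, see \cite[Sections 2 and 3]{Bl}. By Lemma \ref{whit}, the prime $q$ contributes $O(1)$ if $q\mid r$. Otherwise it contributes
\[
\sum_{n\geq-1}\sum_{j\geq0}q^{-2(n+j)-1-ns_1-js_2}\ll q^{1+s_1}.
\]

For $r=0$ we choose $s_1=s_2=s$ and obtain $O(q^{\varepsilon}Y^{-s})$. For $r\geq1$ we choose $s_1=\varepsilon<1/4$ and $s_2=s$. These terms add up to
\[
\ll q^{1+2\varepsilon}a^{-\varepsilon}b^{-s}\sum_{r\geq1}\sum_{d\in\Z}(r^2a^2+d^2)^{\varepsilon-s/2}\ll q^{1+2\varepsilon}a^{\varepsilon}(1+a)Y^{-s}.
\]
Since $a\leq Y^{1/2}$, the lemma follows.\\

\textbf{Proof of Theorem \ref{thm3}.} We may assume $A\geq4$. By Lemma \ref{sym}, $|P|$ is a symmetric function of $a$, $b$ and $c=1/(qab)$. We bound $(qa)^{-A}$ by $(q\min(a,b,c))^{-A}$ and note that $qc=1/Y$. This gives
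\[
q^{-A}|Z(-A)|\leq6\iint_{c\leq a\leq b}|P(a,b)|\,Y^A\,\frac{da\,dY}{aY}.
\]
In this region $1/(qY)\leq a\leq Y^{1/2}$, so the $a$-integral has logarithmic length $O(\log(q(2+Y)))$. We apply Lemma \ref{point} with $s=3$ for $Y\leq1$ and with $s=A+2$ for $Y>1$, and obtain
\[
q^{-A}Z(-A)\ll q^{1+\varepsilon}.
\]
Moreover, $R(A)\ll1$. So the right hand side of \eqref{left} at $\beta=A$ is $O(q^{1+\varepsilon})$.

We have $L(1/2+A,g)\asymp1$, and Stirling's formula gives
\[
\Lambda(1/2+A,g)\gg(1+|t_g|)^AL_\infty(1/2,g).
\]
For $g$ of level one this is $\gg\Lambda(1/2,g)$ by the convexity bound, and we also have
\[
\frac{1-\rho_gq^{-A}}{1-\rho_g^2}\geq\frac{1}{4(1\pm\rho_g)}.
\]
We divide by $H\gg q^{1-\varepsilon}$ and use \eqref{pos} and \eqref{weight2}. This proves the theorem. It also shows that the integral term in \eqref{parseval} is $O(q^{\varepsilon})$.

\section{Proof of the corollaries}\label{cors}

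Put $Q=q(2+|t_f|)$. We first recall why
\begin{equation}\label{logder}
\frac{\Lambda'}{\Lambda}(1,\Pi)\ll\log Q.
\end{equation}
By \eqref{fePi} and the Hadamard factorization, we have for real $x\geq1$
\[
\frac{\Lambda'}{\Lambda}(x,\Pi)+\log q=\sum_{\varrho}\Re\frac{1}{x-\varrho},
\]
where $\varrho$ runs over the zeros of $\Lambda(s,\Pi)$. All terms are non-negative. Since $f$ is not dihedral, $|1-\varrho|\gg1/\log Q$ by \cite[Appendix]{HL}, see also \cite[Theorem 5.44]{IK}. Hence the sum at $x=1$ is at most a constant times the sum at $x=1+1/\log Q$. At the latter point
\[
\frac{L'}{L}(x,\Pi)\leq-\frac{\zeta'}{\zeta}(x)\ll\log Q,
\]
because $\log(\zeta(s)L(s,\Pi))$ has non-negative coefficients. The gamma factors contribute $O(\log Q)$, and \eqref{logder} follows.\\

\textbf{Proof of Corollary \ref{cor1}.} Under \eqref{sign}, the second and third terms on the left of \eqref{main} are non-negative. We drop them and insert \eqref{logder}. This gives the first claim.

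Now let $t_f$ be bounded and assume the Riemann hypothesis for $L(s,\Pi)$. The Borel--Carath\'eodory theorem gives $\log L(s,\Pi)\ll\log q$ in $|s-3|\leq12/5$, while $\log L(s,\Pi)\ll1$ in $|s-3|\leq1$. By the three circles theorem and Cauchy's formula we obtain $\frac{L'}{L}(1,\Pi)=o(\log q)$. The right hand side of \eqref{main} is then $9+o(1)$.\\

\textbf{Proof of Corollary \ref{cor2}.} a) Let $\Delta$ be the positive Laplacian. Integration by parts gives the familiar identity
\[
\langle\Delta(f^2),f^2\rangle=4\langle f^2,|\nabla f|^2\rangle=\tfrac43\bigl(\tfrac14+t_f^2\bigr)\|f\|_4^4.
\]
So the part of the spectrum with eigenvalue larger than $3(\frac14+t_f^2)$ contributes at most $\frac49\|f\|_4^4$ to \eqref{parseval}. By Theorem \ref{thm3} and the last sentence of its proof,
\[
\|f\|_4^4\ll q^{\varepsilon}\Bigl(1+\max_{g\in\B_q^+,\ |t_g|\leq2T+1}L(1/2,g)\Bigr).
\]
For bounded $t_g$ and $q>3$ we have $L(1/2,g)\ll q^{1/4-(1-2\vartheta)/24+\varepsilon}$ with $\vartheta=7/64$ by \cite[Theorem 4]{BlK}. This gives the exponent $167/768$. Any better subconvex bound can be inserted instead.

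b) By Theorem \ref{thm1}, \eqref{logder} and $\mathcal{R}(f)\geq0$, we have for large $q$
\[
-\sum_{g\in\B_q^-}w_f(g)L'(1/2,g)\geq q^{\delta}.
\]
The convexity bound gives $L'(1/2,g)\ll q(1+|t_g|)$. Hence the terms with $|t_g|>q^{\varepsilon}$ contribute $O(1)$, by Theorem \ref{thm3} with $A$ large. By the same theorem the remaining weights have total mass $O(q^{\varepsilon/2})$. So one of the remaining forms satisfies $L'(1/2,g)\leq-q^{\delta-\varepsilon}$. Its $L$-function is negative immediately to the right of $1/2$ and positive at $1$, so it vanishes in between.

\end{document}
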